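# Lower Bounds for Decremental Approximate Shortest Paths via Twisted Cell Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

In the decremental all-pairs shortest paths (APSP) problem, an undirected graph with $m$ edges undergoes edge deletions, and we must answer approximate distance queries. Stretch $\alpha$ is achievable with total update time $m^{1+O(1/\alpha)}$ against an oblivious adversary. The known evidence that a polynomial overhead is necessary for every constant $\alpha$ came from the 3SUM and APSP hypotheses, both of which were refuted in 2026.

We prove that this overhead is necessary under the 3-uniform hyperclique hypothesis. For all $\alpha\ge1$ and $c<1/(42\alpha+20)$, no algorithm with stretch $\alpha$ has total update time $O(m^{1+c})$ and query time $O(m^c)$. This holds in unweighted graphs of maximum degree 3, against an oblivious adversary, and with a small polynomial additive error. It holds even if the algorithm receives arbitrary polynomial preprocessing time for free. The optimal exponent of the overhead is therefore $\Theta(1/\alpha)$. We obtain the same bound for static distance oracles and for $n$-pairs shortest paths.

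Our main tool is the *twisted cell graph*. It packs polynomially more candidate solutions than it has edges, and yet every short path between a query pair certifies one of the candidates.

## 1 Introduction

The input to decremental APSP is an undirected graph $G$ with $n$ vertices and $m$ edges, followed by an online sequence of edge deletions and distance queries. An algorithm is an *$(\alpha,\beta)$-approximation* if it answers a query $(u,v)$ with a value between $\mathrm{dist}_G(u,v)$ and $\alpha\cdot\mathrm{dist}_G(u,v)+\beta$. When $\beta=0$, we say that it has *stretch* $\alpha$. We distinguish the *preprocessing time* spent on the initial graph, the *total update time* spent on all deletions, and the *query time*.

**Algorithms.** Against an oblivious adversary, Chechik [Che18] obtains stretch $(2+\epsilon)k-1$ in total time $mn^{1/k+o(1)}$ with fast queries. This nearly matches the static oracle of Thorup and Zwick [TZ05].

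Deterministic algorithms came later. Chuzhoy and Saranurak [CS21] gave a $(3\cdot2^k,n^{o(1)})$-approximation for unweighted graphs in total time $n^{2.5+2/k+o(1)}$. Chuzhoy [Chu21] reached time $m^{1+\epsilon}$ with polylogarithmic stretch. Haeupler, Long and Saranurak [HLS24] reached stretch $2^{\mathrm{poly}(1/\epsilon)}$ with time $n^\epsilon$ per update.

For a single source, stretch $1+\epsilon$ is now possible in total time $m^{1+o(1)}$ [BGS21], even in directed graphs [CLMW26]. In contrast, every known constant-stretch algorithm for APSP with fast queries pays a polynomial overhead. We ask whether this is inherent.

**Lower bounds.** The Boolean Matrix Multiplication (BMM) and Online Matrix-Vector conjectures give lower bounds for small stretch [DHZ00, HKNS15]. The cell-probe bound of [SVY09] applies to every stretch, but is polynomial only for constant query time.

Abboud, Bringmann, Khoury and Zamir [ABKZ22] proved the first polynomial lower bounds for every constant stretch, using their short cycle removal technique. They showed that an overhead of $m^{\Omega(1/\alpha)}$ is necessary under the 3SUM or the APSP hypothesis. The constant in the exponent was improved under 3SUM in [ABF23, JX23].

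Alman and Vassilevska Williams [AV26] have since refuted both hypotheses. The reductions remain valid, and one may assume directly that their intermediate triangle problems are hard. However, the original evidence for that assumption is gone.

**Our results.** We use the following hypothesis of Lincoln, Vassilevska Williams and Williams [LVW18].

**Hyperclique Hypothesis.** *For every $\delta>0$, no randomized algorithm decides in time $O(\nu^{4-\delta})$ whether a $\nu$-vertex 3-uniform hypergraph has four vertices, every three of which form a hyperedge.*

Refuting it would give an algorithm for Max-3-SAT that is exponentially faster than exhaustive search [LVW18]. To our knowledge, the algorithms of [AV26] do not affect it.

**Theorem 1.1 (Decremental APSP).** *Assume the Hyperclique Hypothesis, and let $\alpha\ge1$ and $0\le c<1/(42\alpha+20)$. There is an $\eta>0$ such that no $(\alpha,m^\eta)$-approximation algorithm for decremental APSP has all of the following:*

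- *polynomial preprocessing time;*
- *total update time $O(m^{1+c})$; and*
- *query time $O(m^c)$.*

*This holds for randomized algorithms against an oblivious adversary, in unweighted undirected graphs of maximum degree 3. It also holds for incremental APSP.*

To our knowledge, the earlier decremental lower bounds for arbitrary constant stretch all charge the algorithm for its preprocessing. Theorem 1.1 allows it, for example, to precompute all exact distances. Since it permits an additive error, it also covers guarantees of the type obtained in [CS21].

Let $c^*(\alpha)$ be the infimum of all $c$ for which stretch $\alpha$ is achievable in unweighted graphs, against an oblivious adversary, with total time $O(m^{1+c})$ and query time $O(m^c)$. Together with [Che18], Theorem 1.1 shows that under the hypothesis, for all $\alpha\ge2$,
$$\frac1{42\alpha+20}\le c^*(\alpha)\le\frac1{\lfloor\alpha/2\rfloor}.$$
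Together with [HLS24], it gives a dichotomy that holds for deterministic and randomized algorithms alike. Total time $m^{1+o(1)}$ with query time $m^{o(1)}$ is achievable for every stretch that grows with $n$, and for no constant stretch.

Our second result concerns static graphs; see [DJVW22, KRV26] for algorithms for this problem.

**Theorem 1.2 (Static distances).** *Under the assumptions of Theorem 1.1, there is an $\eta>0$ such that no randomized algorithm, given an $m$-edge unweighted graph of maximum degree 3 and $m$ vertex pairs, computes $(\alpha,m^\eta)$-approximations of their distances in time $O(m^{1+c})$. In particular, no such distance oracle has preprocessing time $O(m^{1+c})$ and query time $O(m^c)$.*

Our results fall short in two respects. First, they determine the exponent only up to a constant factor, and our constant is worse than those previously derived from 3SUM. Second, they do not decide whether deterministic algorithms can match the oblivious tradeoff, a gap emphasized in [CS21].

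**Technical Highlights.** The idea of encoding a candidate hyperclique as a path, each edge of which forgets part of the candidate, comes from [LVW18]. An edge that forgets one vertex can test the hyperedge on the other three. It is also shared by many candidates, which makes the graph small. In the natural product graph, however, changes to different coordinates commute. A path can then bypass a failed test by a detour of bounded length, so there is no large gap.

We keep only the commutation that is needed to define the graph. The coordinates are arranged in a cycle. Each coordinate is changed by a random permutation *keyed by the coordinates that are not adjacent to it*, in the spirit of a Feistel network [LR88]. Adjacent moves still commute, and at most points no other short relation holds.

Around such a point, the graph looks like the coset graph of a graph product of cyclic groups [Gre90], a geometry known from right-angled buildings [Bou97]. We use the classical theory of amalgams to show that, in this coset graph, every path between a query pair passes all the tests of some candidate.

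Short cycle removal processes the given instance. Our graph, in contrast, does not depend on the instance at all, and the instance only decides which edges are deleted. This is why we can allow arbitrary polynomial preprocessing.

**Organization.** Section 2 contains preliminaries, and Section 3 constructs twisted cell graphs. Section 4 gives the reduction that proves both theorems. Appendix A lists further consequences.

## 2 Preliminaries

Graphs are undirected, and paths are simple. We work in the word RAM model, and $\tilde O$ hides polylogarithmic factors. For a randomized dynamic algorithm, we only require the following on every fixed sequence of operations: each answer is valid with probability at least $2/3$, and the time bounds hold in expectation.

**Hypercliques.** For $h\ge2$, an instance of $\mathrm{HC}_h$ is an $h$-uniform hypergraph with parts $U_1,\dots,U_{h+1}$ of $\nu$ vertices each. A *hyperclique* is a tuple in $U_1\times\dots\times U_{h+1}$ in which every $h$ vertices form a hyperedge. The task is to decide whether one exists. The problem in the Hyperclique Hypothesis reduces to $\mathrm{HC}_3$ by taking four copies of the vertex set.

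**Amalgams.** We write $P*_KM$ for the free product of groups $P$ and $M$ amalgamated along a common subgroup $K$. We use two classical facts.

**Fact 2.1** ([LS77, Theorem IV.2.6]). *In $P*_KM$, a product of one or more factors taken alternately from $P\setminus K$ and $M\setminus K$ is not the identity.*

**Fact 2.2** ([Ser80, Chapter I, §4.4]). *Let $\Lambda=A_1*_{C_2}A_2*_{C_3}\cdots*_{C_s}A_s$, where $C_i$ is a common subgroup of $A_{i-1}$ and $A_i$. Form a graph with a vertex of type $j$ for each coset $\gamma A_j$, and an edge joining $\gamma A_{i-1}$ to $\gamma A_i$ for each coset $\gamma C_i$, where $\gamma\in\Lambda$. This graph is a tree.*

## 3 Twisted Cell Graphs

The following theorem is our main technical result, and it is all that Section 4 uses. The constants hidden in it depend only on $p$ and $L$.

**Theorem 3.1 (Twisted Cell Graph).** *Fix integers $p\ge6$ and $L\ge1$. There is an algorithm that, given an integer $\Delta\ge2$, runs in expected time $\mathrm{poly}(\Delta)$ and computes the following:*

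- *an integer $q=\Theta(\Delta^{L+3})$; we set $\Omega=\mathbb Z_q^{\,p}$, with coordinates indexed by $\mathbb Z_p$, and $N=|\Omega|$;*
- *a graph $H$ with $(p-1)N/\Delta$ edges and maximum degree at most $2\Delta$, each edge having a type in $\{1,\dots,p-1\}$;*
- *for each $x\in\Omega$, a path $P(x)$ with edges $e_1(x),\dots,e_{p-1}(x)$, where $e_i(x)$ has type $i$; and*
- *a set $\mathcal D$ of at most $N/\Delta$ vertex pairs, and a set $B\subseteq\Omega$ of at most $N/\Delta$ points.*

*These objects have the following properties.*

- **(P1)** *Every edge lies on some path $P(x)$. If $e_i(x)=e_i(y)$, then $x$ and $y$ agree in all coordinates other than $i$.*
- **(P2)** *For every $x\in\Omega\setminus B$, the endpoints of $P(x)$ form a pair in $\mathcal D$.*
- **(P3)** *Every path in $H$ of length at most $L$ that connects a pair in $\mathcal D$ contains all of the edges $e_2(y),\dots,e_{p-2}(y)$, for some $y\in\Omega$.*

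We think of $P(x)$ as the *cell* of the candidate $x$. There are $N$ cells, but only $O(N/\Delta)$ edges and query pairs. We prove the theorem in the rest of this section, with the parameters
$$\lambda=L+2,\qquad q=2\lambda^2p^\lambda\Delta^{\lambda+1}.$$

### 3.1 The Group and Its Twisted Action

Let $\Gamma$ be the group with generators $g_i$, for $i\in\mathbb Z_p$, and relations
$$g_i^\Delta=1,\qquad g_ig_{i+1}=g_{i+1}g_i.$$
We denote $C_i=\langle g_i\rangle$ and $A_i=\langle g_i,g_{i+1}\rangle$.

For $S\subseteq\mathbb Z_p$, let $\Gamma_S$ be the group presented by the generators indexed by $S$ and the relations among them. Sending all other generators to $1$ defines a homomorphism $\Gamma\to\Gamma_S$, which is a left inverse of the natural map $\Gamma_S\to\Gamma$. Hence $\Gamma_S$ is the subgroup of $\Gamma$ generated by these generators. We call this homomorphism the *retraction* onto $\Gamma_S$. In particular, $A_i=C_i\times C_{i+1}\cong\mathbb Z_\Delta^2$.

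The *context* of an index $i$ is the set $\mathbb Z_p\setminus\{i-1,i,i+1\}$. For $x\in\Omega$, let $\kappa_i(x)$ be the restriction of $x$ to the context of $i$. For each index $i$ and each possible restriction $\kappa$, choose an independent, uniformly random permutation $\pi_{i,\kappa}$ of $\mathbb Z_q$. The generator $g_i$ acts on $x$ by changing only coordinate $i$, according to the rule
$$x_i\longmapsto\pi^{-1}\big(\pi(x_i)+q/\Delta\big),\qquad\text{where }\pi=\pi_{i,\kappa_i(x)}.$$

This move does not change $\kappa_i(x)$, so $g_i^t$ replaces $x_i$ by $\pi^{-1}(\pi(x_i)+tq/\Delta)$. Therefore, $g_i^\Delta$ acts trivially, and $g_i^t$ changes $x_i$ whenever $t\not\equiv0\pmod\Delta$.

The moves $g_i$ and $g_{i+1}$ commute, because neither reads the coordinate that the other writes. We thus obtain a right action of $\Gamma$ on $\Omega$. Every orbit of $C_i$ has $\Delta$ points, and every orbit of $A_i$ has $\Delta^2$ points.

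### 3.2 Bounding the Number of Bad Points

A *syllable* is an element $g_i^t$, and we call $i$ its index. A nonempty sequence of syllables is a *reduced word* if two conditions hold:

- no exponent is divisible by $\Delta$; and
- between any two syllables with the same index $i$, there is a syllable whose index lies in the context of $i$.

A point $x\in\Omega$ is *good* if no reduced word with at most $\lambda$ syllables fixes $x$. Otherwise it is *bad*.

**Observation 3.2.** *Let $x$ be good, and let $\gamma\in\Gamma$ be a product of at most $\lambda$ syllables. If $x\gamma=x$, then $\gamma=1$.*

*Proof.* Suppose that $\gamma\ne1$, and write $\gamma$ with as few syllables as possible. No exponent is divisible by $\Delta$. If two consecutive occurrences of an index $i$ were separated only by the indices $i\pm1$, we could move them together and merge them. The word is therefore reduced, so it does not fix $x$. ∎

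**Lemma 3.3.** *For every $x\in\Omega$ and every reduced word with at most $\lambda$ syllables, the probability that the word fixes $x$ is at most $\lambda^2/q$.*

*Proof.* Let the word be $g_{i_1}^{t_1}\cdots g_{i_\ell}^{t_\ell}$. Set $x^0=x$ and $x^r=x^{r-1}g_{i_r}^{t_r}$. Call step $r$ *fresh* if coordinate $i_r$ of $x^r$ differs from coordinate $i_r$ of each of $x^0,\dots,x^{r-1}$. If all steps are fresh, then $x^\ell\ne x$.

We reveal each permutation when it is first used. Suppose that steps $1,\dots,r-1$ are fresh, and let $i=i_r$. We claim that the permutation used in step $r$ has not yet been revealed.

Indeed, let $r'<r$ be any step with index $i$. Since the word is reduced, some step between $r'$ and $r$ has an index $j$ in the context of $i$. Coordinate $j$ of $x^{r-1}$ was therefore written by a fresh step later than $r'$, so it differs from coordinate $j$ of $x^{r'-1}$. Hence $\kappa_i(x^{r-1})\ne\kappa_i(x^{r'-1})$, which proves the claim.

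Conditioned on everything revealed so far, the new value of coordinate $i$ is thus uniform among the $q-1$ values other than its current one. At most $r-1$ of these values appeared in this coordinate earlier. The probability that some step is not fresh is therefore at most
$$\sum_{r=1}^{\ell}\frac{r-1}{q-1}\le\frac{\lambda^2}{q}.\qquad∎$$

There are at most $(p\Delta)^\lambda$ reduced words with at most $\lambda$ syllables. By Lemma 3.3, each point is bad with probability at most $(p\Delta)^\lambda\lambda^2/q=1/(2\Delta)$. By Markov's inequality, with probability at least $1/2$ there are at most $N/\Delta$ bad points.

We can list the bad points in time $\mathrm{poly}(\Delta)$ by trying all points and all words. We resample the permutations until at most $N/\Delta$ points are bad, and we let $B$ be the set of bad points. The action is fixed from now on.

### 3.3 The Graph

For each $0\le j\le p-1$, the graph $H$ has one *vertex of type $j$* for every orbit $xA_j$. For each $1\le i\le p-1$, it has one *edge of type $i$* for every orbit $xC_i$. This edge joins $xA_{i-1}$ to $xA_i$, which is well defined because $C_i\subseteq A_{i-1}\cap A_i$. There are no edges of type $0$.

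Let $e_i(x)=xC_i$, so that $P(x)$ connects $xA_0$ to $xA_{p-1}$. We set
$$\mathcal D=\{(xA_0,\;xA_{p-1}) : x\text{ is good}\}.$$

There are $N/\Delta$ edges of each type. A vertex of type $j$ contains $\Delta$ orbits of $C_j$ and $\Delta$ orbits of $C_{j+1}$, so its degree is at most $2\Delta$. Since $C_0\subseteq A_0\cap A_{p-1}$, the pair defined by $x$ depends only on the orbit $xC_0$. Hence $|\mathcal D|\le N/\Delta$.

Properties (P1) and (P2) follow directly from the definitions. It remains to prove (P3).

### 3.4 Paths in the Universal Graph

Let $\widetilde H$ be the graph defined in the same way as $H$, with cosets in $\Gamma$ in place of orbits. Its vertices are the cosets $\gamma A_j$, and its edges are the cosets $\gamma C_i$ for $1\le i\le p-1$. Left multiplication by any element of $\Gamma$ is an automorphism of $\widetilde H$ that preserves types.

**Lemma 3.4.** *Every path in $\widetilde H$ from $A_0$ to $A_{p-1}$ contains all of the edges $\gamma C_2,\dots,\gamma C_{p-2}$, for some $\gamma\in\Gamma$.*

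*Proof.* Define the subgroups
$$\Gamma'=\langle g_1,\dots,g_{p-1}\rangle,\qquad K=\langle g_1,g_{p-1}\rangle,\qquad M=\langle g_0,g_1,g_{p-1}\rangle=K\times C_0.$$
Comparing presentations gives
$$\Gamma=\Gamma'*_KM,\qquad\Gamma'=A_1*_{C_2}A_2*_{C_3}\cdots*_{C_{p-2}}A_{p-2}.$$
The retraction onto $K$ fixes $K$ pointwise. It maps $A_1$ to $C_1$, maps $A_{p-2}$ to $C_{p-1}$, and maps each $A_j$ with $2\le j\le p-3$ to $\{1\}$. Consequently,
$$K\cap A_1=C_1,\qquad K\cap A_{p-2}=C_{p-1},\qquad K\cap A_j=\{1\}\ \text{ for }2\le j\le p-3.\tag{1}$$

**Finding a segment.** Call a vertex *outer* if its type is $0$ or $p-1$. Cut the given path at its outer vertices into segments $1,\dots,s$. Each segment has at least two edges, since no edge joins two outer vertices. Its first and last edges have type $1$ or $p-1$, and all its other edges have types in $\{2,\dots,p-2\}$.

Let $a_r$ and $b_r$ be coset representatives of the first and the last edge of segment $r$. Representatives of two edges that meet at a vertex of type $j$ differ by right multiplication by an element of $A_j$. This has three consequences.

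- The element $\gamma_r=a_r^{-1}b_r$ lies in $\Gamma'$, because all interior vertices of a segment have types in $\{1,\dots,p-2\}$.
- For $1\le r<s$, the element $z_r=b_r^{-1}a_{r+1}$ lies in $A_0$ or in $A_{p-1}$. The two edges that meet at this outer vertex are distinct and have the same type, so the $C_0$-component of $z_r$ is nontrivial. Hence $z_r\in M\setminus K$.
- We have $a_1\in A_0$ and $b_s\in A_{p-1}$, so $z=b_s^{-1}a_1$ lies in $M$.

The product of these elements telescopes:
$$\gamma_1z_1\gamma_2z_2\cdots z_{s-1}\gamma_s\,z=1.$$
Suppose that no $\gamma_r$ lies in $K$. If $z\notin K$, the identity contradicts Fact 2.1. If $z\in K$, then $\gamma_sz\in\Gamma'\setminus K$, and we again contradict Fact 2.1. Therefore $\gamma_r\in K$ for some $r$.

**Analyzing the segment.** Translate segment $r$ by $a_r^{-1}$, and write $k=\gamma_r$. Its first edge is now $C$ and its last edge is $kC'$, where $C,C'\in\{C_1,C_{p-1}\}$. Removing these two edges leaves a path $Q$ from a vertex $A$ to a vertex $kA'$, where $A,A'\in\{A_1,A_{p-2}\}$.

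The path $Q$ lies in the subgraph $T$ formed by the edges of types $2,\dots,p-2$ that have representatives in $\Gamma'$. By Fact 2.2, $T$ is a tree.

The path $Q$ has at least one edge. Otherwise $A$ and $kA'$ are the same vertex, so $A=A'$ and $C=C'$. Then $k\in K\cap A=C$ by (1), and so the first and last edges of the segment coincide, which is impossible.

Let $Q_0$ be the path in $T$ with edges $C_2,\dots,C_{p-2}$. It connects $A_1$ to $A_{p-2}$. Let $T_K$ be the union of its translates $k'Q_0$ over all $k'\in K$.

The translates $k'Q_0$ and $k'g_1^tQ_0$ share the vertex $k'A_1$. Similarly, $k'Q_0$ and $k'g_{p-1}^tQ_0$ share the vertex $k'A_{p-2}$. Since $g_1$ and $g_{p-1}$ generate $K$, the graph $T_K$ is connected. It contains both endpoints of $Q$, and $T$ is a tree, so $Q\subseteq T_K$.

By (1), distinct translates share no vertex whose type is in $\{2,\dots,p-3\}$. Every such vertex therefore has degree 2 in $T_K$. The path $Q$ has at least one edge, and it starts and ends at vertices of type $1$ or $p-2$. It must therefore traverse the whole translate $k'Q_0$ that contains its first edge. The lemma follows with $\gamma=a_rk'$. ∎

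### 3.5 Completing the Proof of Theorem 3.1

Let $x$ be good. Consider a path in $H$ with vertices $v_0=xA_0,v_1,\dots,v_\ell=xA_{p-1}$ and edges $f_1,\dots,f_\ell$, where $\ell\le L$. Let $j_r$ be the type of $v_r$, and let $i_r$ be the type of $f_r$.

We lift the path to $\widetilde H$, starting with $\gamma_0=1$. Suppose that $x\gamma_{r-1}\in v_{r-1}$. The group $A_{j_{r-1}}$ is the direct product of two cyclic factors, and $f_r\subseteq v_{r-1}$ is an orbit of one of them. Hence there is a single syllable $\sigma_r$ from the other factor such that $x\gamma_{r-1}\sigma_r\in f_r$. Set $\gamma_r=\gamma_{r-1}\sigma_r$, so that $x\gamma_r\in f_r\subseteq v_r$.

The edge $\gamma_rC_{i_r}$ of $\widetilde H$ joins $\gamma_rA_{j_{r-1}}=\gamma_{r-1}A_{j_{r-1}}$ to $\gamma_rA_{j_r}$. These edges thus form a walk from $A_0$ to $\gamma_\ell A_{p-1}$. The map $\gamma\mapsto x\gamma$ sends this walk to the original path, so the walk is itself a path.

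Since $x\gamma_\ell\in xA_{p-1}$, there is an $a\in A_{p-1}$ with $x\gamma_\ell a=x$. The element $\gamma_\ell a$ is a product of at most $\ell+2\le\lambda$ syllables, so $\gamma_\ell a=1$ by Observation 3.2. The lifted path therefore ends at $A_{p-1}$.

By Lemma 3.4, it contains the edges $\gamma C_2,\dots,\gamma C_{p-2}$ for some $\gamma$. Their images are $e_2(y),\dots,e_{p-2}(y)$, where $y=x\gamma$. This proves (P3) and completes the proof of Theorem 3.1. ∎

## 4 APSP

We give the reduction for every uniformity $h\ge2$. Define
$$c_h(\alpha)=\frac1{(h+4)\big((h+3)\alpha+3\big)-1}.$$
Since $c_3(\alpha)=1/(42\alpha+20)$, Theorems 1.1 and 1.2 are the case $h=3$ of the following theorem.

**Theorem 4.1.** *Let $h\ge2$, $\alpha\ge1$ and $0\le c<c_h(\alpha)$. There is an $\eta>0$ with the following property. Suppose that one of the following problems has an $(\alpha,m^\eta)$-approximation algorithm on unweighted graphs of maximum degree 3:*

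1. *decremental or incremental APSP, with polynomial preprocessing time, total update time $O(m^{1+c})$, and query time $O(m^c)$; or*
2. *computing the distances of $m$ given pairs, in time $O(m^{1+c})$.*

*Then $\mathrm{HC}_h$ has a randomized algorithm with running time $O(\nu^{h+1-\delta'})$, for some $\delta'>0$.*

We first treat a decremental algorithm, which we denote by $\mathcal A$.

**Parameters.** Set
$$p=h+4,\qquad L=\lfloor(p-1)\alpha\rfloor,\qquad R=p(L+3).$$
Since $c<c_h(\alpha)\le1/(R-1)$, we can choose $0<\eta_0<1$ such that
$$\delta:=R-(R-1+\eta_0)(1+c)>0.$$
Let $\eta=\eta_0/(2R)$. Given an instance of $\mathrm{HC}_h$, set $\Delta=\lfloor\nu^\xi\rfloor$, for a small constant $\xi>0$ that we fix below. We apply Theorem 3.1, obtaining $q,H,\mathcal D,B$, with $N=\Theta(\Delta^R)$.

**The Graph $G_0$.** Replace each vertex $v$ of $H$ by a binary tree rooted at $v$, of depth at most $d=\lceil\log_2(2\Delta)\rceil$, with one leaf for each edge incident to $v$. Replace each edge of $H$ by a path of $W=\lceil\Delta^{\eta_0}\rceil$ edges between the two corresponding leaves. To *remove* an edge of $H$, we delete one designated edge of its path.

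The resulting graph $G_0$ is simple, has maximum degree at most 3, and has
$$m=\Theta(WN/\Delta)=\Theta(\Delta^{R-1+\eta_0})$$
edges. Both $d$ and $m^\eta=O(\Delta^{\eta_0/2})$ are $o(W)$, and $L+1>(p-1)\alpha$. Hence, for all large enough $\nu$,
$$\alpha(p-1)(W+2d)+m^\eta<(L+1)W.\tag{2}$$

We preprocess $O(\log\nu)$ independent copies of $\mathcal A$ on $G_0$. We choose $\xi$ small enough that $q^4\le\nu$, and that the construction and all the preprocessing together take expected time $\tilde O(\nu)$.

**Splitting the Instance.** Partition $U_1$ into groups of $q^4$ vertices, and each other part into groups of $q$ vertices, padding with isolated vertices. A *subinstance* consists of one group from each part. There are $O(\nu^{h+1}/N)$ subinstances, since $N=q^{h+4}$.

Within a subinstance, we identify each point $x\in\Omega$ with a tuple $(u_1(x),\dots,u_{h+1}(x))$. The vertex $u_1(x)$ is indexed by $(x_0,x_1,x_2,x_{p-1})$. For $2\le j\le h+1$, the vertex $u_j(x)$ is indexed by $x_{j+1}$. This identification is a bijection, and for every $1\le j\le h+1$, coordinate $j+1$ affects only $u_j(x)$.

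For $1\le j\le h+1$, we say that the edge $e_{j+1}(x)$ *fails* if the $h$ vertices $u_{j'}(x)$ with $j'\ne j$ do not form a hyperedge. By (P1), this does not depend on which point $x$ represents the edge. Edges of types $1$ and $p-1$ never fail. Since $h+2=p-2$,
$$x\text{ is a hyperclique}\iff\text{none of }e_2(x),\dots,e_{p-2}(x)\text{ fails}.\tag{3}$$

**The Algorithm.** We process each subinstance as follows.

1. Test directly whether any point of $B$ is a hyperclique.
2. In every copy of $\mathcal A$, remove all failing edges.
3. Query every pair of $\mathcal D$ in every copy. *Flag* a pair if a majority of the copies return an estimate below $(L+1)W$.
4. Restore each copy to its state right after the preprocessing, using a log of the memory words that it overwrote.

We report that a hyperclique exists if Step 1 ever finds one, or if any pair is ever flagged.

**Correctness.** The operations given to a copy of $\mathcal A$ do not depend on its random choices. Each subinstance is therefore a legal execution against an oblivious adversary. By a Chernoff bound and a union bound over the $O(\nu^{h+1})$ queries, with high probability a majority of the copies answer each query validly. We assume that this happens.

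Suppose that a hyperclique exists, and let $x$ represent it in its subinstance. If $x\in B$, then Step 1 finds it. Otherwise, the endpoints of $P(x)$ form a pair in $\mathcal D$ by (P2), and no edge of $P(x)$ is removed by (3). The distance of this pair is then at most $(p-1)(W+2d)$, so it is flagged by (2).

Conversely, suppose that a pair is flagged. At least one of its valid estimates is below $(L+1)W$, and hence so is its distance. A shortest path between the pair traverses at most $L$ of the length-$W$ paths. Contracting the binary trees, we obtain a path of length at most $L$ in $H$ that connects the pair and has no failing edge. By (P3), it contains $e_2(y),\dots,e_{p-2}(y)$ for some $y$. By (3), the point $y$ is a hyperclique.

**Running Time.** Step 1 and the search for failing edges take time $O(N/\Delta)$. For each copy of $\mathcal A$, Steps 2–4 take expected time
$$O\big(m^{1+c}+|\mathcal D|\cdot m^c\big)=O(m^{1+c})=O(\Delta^{R-\delta})=O(N/\Delta^\delta).$$
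Summing over all copies and subinstances, and adding the time to read the input, the total expected time is
$$\tilde O\big(\nu^h+\nu^{h+1}/\Delta^\delta\big)=\tilde O\big(\nu^h+\nu^{h+1-\xi\delta}\big).$$
By Markov's inequality, we can stop the algorithm after a constant multiple of this bound and still have a bounded probability of error.

**The Other Two Settings.** For incremental APSP, we start from $G_0$ with all designated edges missing. In Step 2, we insert the designated edges of those edges of $H$ that do not fail.

For the static problem, we build the graph of Step 2 from scratch, in time $O(m)$. We then run the given algorithm $O(\log\nu)$ times on the pairs of $\mathcal D$, repeating pairs if necessary.

In both settings the queried graph is the same as before, so the analysis is unchanged. This completes the proof of Theorem 4.1. ∎

## A Additional Applications

**Weaker hypotheses.** It is enough that $\mathrm{HC}_h$ requires time $\nu^{h+1-o(1)}$ for *some* fixed $h$. Theorem 4.1 then gives both lower bounds with exponent $c_h(\alpha)=\Omega(1/(h^2\alpha))$. Equivalently, a constant-stretch algorithm with total time $m^{1+o(1)}$ and query time $m^{o(1)}$ would yield polynomially faster hyperclique detection in every uniformity.

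**Combinatorial algorithms.** The problem $\mathrm{HC}_2$ is triangle detection, and our reduction uses no fast matrix multiplication. For combinatorial algorithms, truly subcubic triangle detection is equivalent to truly subcubic BMM [VW18]. Under the BMM conjecture, both of our lower bounds therefore hold for combinatorial algorithms, for every $c<c_2(\alpha)=1/(30\alpha+17)$.
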